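# Sharp asymptotics for the Pythagoras numbers of real forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p(n,2d)$ be the least $p$ such that every sum of squares of real forms of degree $d$ in $n$ variables is a sum of $p$ squares. Let $N$ be the dimension of the space of forms of degree $2d$. We prove that $p(n,2d)\sim\sqrt{2N}$ for every fixed $n\ge4$ as $d\to\infty$, and for every fixed $d$ as $n\to\infty$. We prove the same for biquadratic forms.

## 1. Introduction

Put $N=\binom{n+2d-1}{2d}$. The Pythagoras number $p(n,2d)$ is the smallest rank $k$ at which the Burer–Monteiro problem $\min\|h_1^2+\dots+h_k^2-f\|$ has the same value as the convex sum-of-squares problem for every target $f$. Determining this rank is the first of the two questions raised by Blekherman, Sinn, Velasco and Zhang [BSVZ, §1.1]. The problem goes back to Hilbert's theorem $p(3,4)=3$.

The best previously known results are as follows.

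- Choi, Lam and Reznick [CLR] proved $\binom{p+1}2\le N$, so $p<\sqrt{2N}$. This is the Barvinok–Pataki bound, valid for any semidefinite program with $N$ constraints.
- For fixed $n\ge4$, Scheiderer [S] proved, **assuming a conjecture of Iarrobino and Kanev**, that
$$p(n,2d)\ge\Big(\sqrt{(2^n-2n)/(n-1)!}-o(1)\Big)\,d^{(n-1)/2}.$$
His method of imposing general real zeros is generalized by quadratic persistence [BSSV]. Laplagne [L] showed that it is not sharp for $(n,2d)=(5,4)$.
- For $n=3$ and $d\ge2$, Zhu, Cui, Wei, Zou and Nie [Z] proved $p(3,2d)=d+1$, completing work in [S, BDS]. This is asymptotically half of $\sqrt{2N}$.
- For fixed $d$, the bounds of [CLR] differ by a constant factor. For quartics they are about $0.092\,n^2$ and $0.289\,n^2$.
- For biquadratic forms in $n+n$ variables, Blekherman, Dunbar and Zhou [BDZ, Theorem 1.3] place the Pythagoras number between $(1-1/\sqrt2-o(1))n^2$ and $(1/\sqrt2+o(1))n^2$.

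We close all three asymptotic gaps, unconditionally.

**Theorem.**

**(a)** For every fixed $n\ge4$, as $d\to\infty$,
$$p(n,2d)\sim\sqrt{2N}\sim\sqrt{\frac{2^n}{(n-1)!}}\;d^{(n-1)/2}.$$

**(b)** For every fixed $d\ge2$, as $n\to\infty$,
$$p(n,2d)\sim\sqrt{2N}\sim\sqrt{\frac{2}{(2d)!}}\;n^d .$$

**(c)** The Pythagoras number of biquadratic forms in $n_1+n_2$ variables is $(1/\sqrt2+o(1))\,n_1n_2$ as $\min(n_1,n_2)\to\infty$.

The lower bounds are new. Part (a) exceeds Scheiderer's conditional bound for every $n\ge4$, by a factor $\sqrt2$ when $n=4$.

Sums of $k$ squares form a closed set. So in these regimes, if $k\le(1-\varepsilon)\sqrt{2N}$, a nonempty open set of sums of squares cannot be certified at rank $k$. The rank savings available for binary and ternary forms do not persist. We make no claim about $n$ and $d$ growing together.

For (a), we work in the Chebyshev basis and construct a flexible family of faces of the cone of sums of squares (§3). Their exponents lie on thin plates near the boundary of the Newton polytope. We place the plates so that signed sums of their points cover almost all exponents (§4). A digit construction then obtains almost every exponent from its own product of two generators (§§5–6). Parts (b) and (c) use random real zeros and free probability (§7).

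## 2. Facial subspaces

Let $S$ be a finite-dimensional space of real Laurent polynomials, and let $p(S)$ be the Pythagoras number for sums of squares of elements of $S$. For a subspace $W$, let $W^2$ be the span of all products of two elements of $W$. The upper bound $\binom{p(S)+1}{2}\le N:=\dim S^2$ holds in this generality [CLR, BSSV].

Call $W\subseteq S$ *facial* if $\sum h_i^2=\sum w_j^2$ with $h_i\in S$ and $w_j\in W$ forces all $h_i\in W$. Call a quadratic form on a subspace $U$ *Hankel* if its value at $h$ is a linear function of $h^2$. If $U$ is facial, then so are:

- **(F1)** the kernel of a positive semidefinite Hankel form on $U$;
- **(F2)** the space $\{h\in U:\operatorname{supp}f(h)\subseteq C\}$, where $C$ is convex and $f$ is a linear map into real Laurent polynomials such that $f(h)^2$ is a linear function of $h^2$.

The first is immediate. The second holds because the Newton polytope of a sum of real squares $\sum f_i^2$ is twice the convex hull of the supports of the $f_i$ [R].

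**Lemma 1.** If $W$ is facial of dimension $k$, then $p(S)\ge k-\sqrt{k(k+1)-2\dim W^2}$.

*Proof.* We may assume $p=p(S)<k$. The sums of squares of elements of $W$ form a full-dimensional cone in $W^2$. Each is a sum of $p$ squares of elements of $W$, so it has a $k\times k$ Gram matrix of rank at most $p$. Counting dimensions gives $\dim W^2\le\binom{k+1}2-\binom{k-p+1}2$. ∎

It therefore suffices to find, for each small $\varepsilon>0$ and all large values of the growing parameter, a facial $W$ with
$$\tfrac12(\dim W)^2\le(1+O(\varepsilon))N,\qquad \dim W^2\ge(1-O(\varepsilon))N.\tag{1}$$

## 3. Faces supported on plates

In §§3–6 we fix $m=n-1\ge3$. The group $G=\{\pm1\}^m$ acts on $\mathbb R^m$ by sign changes, and $|\eta|$ denotes the coordinatewise absolute value. For $\alpha\in\mathbb Z^m$ put $[\alpha]=\sum_{\tau\in G}x^{\tau\alpha}$. Then
$$[\alpha][\beta]=\sum_{\tau\in G}[\alpha+\tau\beta],\qquad[\eta]=[\,|\eta|\,],$$
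and the $[\eta]$ with $\eta\in\mathbb N^m$ are linearly independent.

Dehomogenize and substitute $x_i+x_i^{-1}$ for the $i$th variable. This identifies the forms of degree $d$, compatibly with products, with
$$S=\operatorname{span}\{[\alpha]:\|\alpha\|_1\le d\}.$$

Define
$$z(\alpha)=\sum_i\alpha_i,\qquad \xi(\alpha)=\sum_i(i-1)\alpha_i,\qquad L=\mathbb Z^m\cap\ker z\cap\ker\xi .$$
For a positive integer $q_a$ put
$$\lambda_a=q_az+\xi,\qquad u_a=q_a(e_2-e_1)-e_1,\qquad L_a=\mathbb Z^m\cap\ker\lambda_a=L\oplus\mathbb Zu_a .$$

A *plate* is a set $P_a=\gamma_a+(C_a\cap L_a)$, where $\gamma_a\in\mathbb Z^m$ and $C_a=-C_a$ is a compact convex subset of $\ker\lambda_a$. For $\alpha\in P_a$ write $\alpha^*=2\gamma_a-\alpha$. A finite family of plates is *admissible* if:

- **(A1)** for some $\theta>0$, every point of every plate has all coordinates greater than $\theta$ and satisfies $d-\theta\le z\le d$;
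- **(A2)** the $q_a$ are distinct, and $\lambda_a<\lambda_a(\gamma_a)$ on $P_b$ whenever $b\ne a$.

The next proposition uses two reserved plates to impose arbitrary linear relations among the others.

**Proposition 2.** Let $(P_a)$ be admissible, and let $F=-F$ be the set of lattice points of a compact convex subset of $L_{\mathbb R}$. Assume that $\gamma_a+ju_a+F\subseteq P_a$ for $a=1,2$ and $1\le j\le K$.

Let $A_1,\dots,A_K$ be finite lists of points $\alpha$, each with $\alpha+F$ contained in some $P_a$, $a\ge3$. Let $W_0$ be the span of
$$w_{j,\phi}=\sum_{\alpha\in A_j}\big([\alpha+\phi]+[(\alpha+\phi)^*]\big)\qquad(1\le j\le K,\ \phi\in F).$$
Then there is a facial $W\subseteq S$ with $\dim W=K\cdot\#F$ and $\dim W^2\ge\dim W_0^2$.

*Proof.* **Step 1: removing the interior.** Let $A=\bigcup_{\tau,a}\tau P_a$. By (F2), the elements $h=\sum c(\alpha)x^\alpha$ of $S$ supported in $\operatorname{conv}A$ form a facial space.

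The coefficients of $\lambda_a$ are positive. So by (A2), the lattice points of $\operatorname{conv}A$ maximizing $\lambda_a$ are exactly those of $P_a$. The coefficient of $x^{2\gamma_a}$ in $h^2$ is therefore $\sum_{\alpha\in P_a}c(\alpha)c(\alpha^*)$. Since $c(-\alpha)=c(\alpha)$, the constant term of $h^2$ is $\sum c(\alpha)^2$. Hence
$$\sum_\alpha c(\alpha)^2-2^m\sum_a\sum_{\alpha\in P_a}c(\alpha)c(\alpha^*)=\sum_{\alpha\notin A}c(\alpha)^2+2^{m-1}\sum_a\sum_{\alpha\in P_a}\big(c(\alpha)-c(\alpha^*)\big)^2$$
is a Hankel form. By (F1), the space $U$ of all $h\in S$ supported in $A$ with $c(\alpha)=c(\alpha^*)$ on each plate is facial.

For $h\in U$ write
$$v_a=\sum_{\alpha\in P_a}c(\alpha)x^{\alpha-\gamma_a}=\sum_{j\in\mathbb Z}x^{ju_a}c_{a,j},\qquad\operatorname{supp}c_{a,j}\subseteq L .$$
With $\bar f(x)=f(x^{-1})$ we have $c_{a,-j}=\bar c_{a,j}$. We use the inner product in which monomials are orthonormal. Then $\|v_a\|^2$ is the coefficient of $x^{2\gamma_a}$ in $h^2$, so it is Hankel.

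**Step 2: for $a\ne b$, the product $c_{a,j}c_{b,j'}$ is a linear function of $h^2$.** Let $\alpha\in P_a$, $\beta\in P_b$ and $\alpha',\beta'\in A$ satisfy $\alpha+\beta\equiv\alpha'+\beta'\pmod L$. Points of $A$ outside the plates have $z<d-2\theta$, while $z(\alpha+\beta)\ge2d-2\theta$. So $\alpha'$ and $\beta'$ lie in plates.

The map $(\xi,z)$ sends all plates into the graph of the concave function
$$y\mapsto\min_i\frac{\lambda_i(\gamma_i)-y}{q_i}.$$
By (A2), this function has slope $-1/q_i$ near each point of $\xi(P_i)$. If two different pairs of points on a concave graph have the same sum, the function is affine on the interval spanned by all four. Since $q_a\ne q_b$, it follows that $\{\alpha',\beta'\}\equiv\{\alpha,\beta\}\pmod L$.

So the part of $h^2$ supported on $\alpha+\beta+L$ is a fixed monomial times $2c_{a,j}c_{b,j'}$, where $j,j'$ index the cosets of $\alpha,\beta$. This proves the claim. Taking coefficients of $c_{a,j}c_{b,-j'}$ shows that
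$$\langle x^\delta c_{a,j},\,x^{\delta'}c_{b,j'}\rangle\ \text{ is Hankel on }U\qquad(a\ne b,\ \ \delta,\delta'\in\mathbb Z^m).\tag{2}$$

**Step 3: linking the reserved plates.** The Hankel form
$$\|v_1\|^2+\|v_2\|^2-2\sum_{1\le|j|\le K}\langle c_{1,j},c_{2,j}\rangle$$
is positive semidefinite. Its kernel is given by $c_{1,j}=c_{2,j}=:f_j$ for $1\le|j|\le K$, and $c_{1,j}=c_{2,j}=0$ for all other $j$. On this kernel $f_j^2=c_{1,j}c_{2,j}$ is a linear function of $h^2$. By (F2) we may further impose $\operatorname{supp}f_j\subseteq F$. Call the resulting facial space $U'$.

**Step 4: attaching the other plates.** For $a\ge3$ put
$$\Phi_a=\sum_{j=1}^K\ \sum_{\alpha\in A_j,\ \alpha\in P_a}x^{\alpha-\gamma_a}f_j .$$
For $\kappa>0$, the form $\sum_{a\ge3}\|v_a-\kappa(\Phi_a+\bar\Phi_a)\|^2$ is Hankel on $U'$. Indeed, $\|v_a\|^2$ is Hankel, and every other term is of type (2), because $f_j$ may be read as either $c_{1,j}$ or $c_{2,j}$.

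Its kernel $W$ is facial and is freely parametrized by $f_1,\dots,f_K$ with supports in $F$. It has a basis $w_{j,\phi}+\kappa^{-1}w'_{j,\phi}$, where $w'_{j,\phi}$ comes from plates 1 and 2 and does not depend on $\kappa$. Rank is lower semicontinuous, so $\dim W^2\ge\dim W_0^2$ for large $\kappa$. ∎

## 4. Placing the plates

Put $t=\lfloor m/2\rfloor$. From now on, $\sigma$ denotes an element of $G$ with exactly $t$ entries $-1$.

The forms $z,\xi$ are independent on any two coordinates. So $L_{\mathbb R}$, of dimension $m-2$, meets each eigenspace of each $\sigma$ in dimension at most $m-2-t$. Choose a rational $t$-dimensional subspace of $L_{\mathbb R}$ meeting all these eigenspaces trivially, and let $H$ be its lattice of integer points. Since $H_{\mathbb R}\cap\sigma H_{\mathbb R}$ is $\sigma$-invariant, it is zero.

As $2t>m-2$, we have $\sigma H\not\subseteq L$. So there is a $q_0$ such that $\lambda_a$ is nonzero on every $\sigma H$ whenever $q_a\ge q_0$.

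**Lemma 3.**

(i) If $q_a\neq q_b$, no coordinate vanishes identically on $\ker\lambda_a\cap\sigma\ker\lambda_b$.

(ii) Let a finite ordered index set be divided into types I and II. There are arbitrarily large $q_a$, increasing in the given order, such that $L_a+\sigma L_b=\mathbb Z^m$ for all $\sigma$, all $a$ of type I and all $b$ of type II.

*Proof.* Consider the matrix with rows $\lambda_a$ and $\lambda_b\circ\sigma$, with columns numbered $0,\dots,m-1$. Up to sign, its minor on columns $i,j$ is
$$(j-i)(q_a-q_b)\qquad\text{or}\qquad(q_a+i)(q_b+j)+(q_a+j)(q_b+i),$$
according as the signs of $\sigma$ in these columns agree or differ. Both kinds occur.

(i) All these minors are nonzero. Since $m\ge3$, the row space contains no coordinate functional.

(ii) It suffices that the matrix have rank two modulo every prime. It then maps $\mathbb Z^m$ onto $\mathbb Z^2$, so the kernels of its two rows generate $\mathbb Z^m$.

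Choose the $q$'s successively by the Chinese remainder theorem. Modulo each prime at most $m$, take $q\equiv0$ for type I and $q\equiv-1$ for type II. The minor on columns $0,1$ is then $\pm1$ modulo these primes.

If the rank drops modulo a prime greater than $m$, the formulas show that this prime divides both $q_a+i$ and $q_b+i$ for some $0\le i<m$. To prevent this, take each new $q\equiv1$ modulo every prime greater than $m$ that divides $q'+i$ for an earlier $q'$ and some $0\le i<m$. ∎

For points $\alpha,\beta$ of plates, the product $([\alpha]+[\alpha^*])([\beta]+[\beta^*])$ has $2^{m+2}$ formal terms $[\alpha'+\tau\beta']$, where $\alpha'\in\{\alpha,\alpha^*\}$, $\beta'\in\{\beta,\beta^*\}$ and $\tau\in G$. One of them is $[\alpha+\sigma\beta]$. The points $|\alpha'+\tau\beta'|$ from the other terms are the *echoes* of $(\alpha,\beta,\sigma)$. We will confine the echoes to a small set.

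We first work at scale $d=1$. A *real plate* is a set $\Gamma_a=o_a+C_a$, where $C_a=-C_a$ is an $(m-1)$-dimensional compact convex subset of $\ker\lambda_a$. Reflections and echoes are defined as before. A superscript $\circ$ denotes relative interior. Let
$$\Omega=\{\eta\in\mathbb R_{>0}^m:z(\eta)<2\},$$
and normalize volume so that $\operatorname{vol}\Omega=1$.

**Proposition 4.** Let $0<\varepsilon<1/10$. There are finitely many real plates with $q_a\ge q_0$, a finite union $\mathcal Z$ of open cubes, and finitely many disjoint closed cubes $Q_i\subset\Omega$, such that:

1. (A1) and (A2) hold with $d=1$ and with strict inequalities.
2. $\operatorname{vol}\mathcal Z\le3\varepsilon$ and $\sum\operatorname{vol}Q_i\ge1-4\varepsilon$.
3. Each $Q_i$ has a triple $(a,b,\sigma)$ with $a,b\ge3$ and $L_a+\sigma L_b=\mathbb Z^m$. Every $\eta\in Q_i$ equals $\alpha+\sigma\beta$, where $\alpha\in\Gamma_a^\circ$ and $\beta\in\Gamma_b^\circ$ depend continuously on $\eta$, and all echoes of $(\alpha,\beta,\sigma)$ lie in $\mathcal Z$.

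*Proof.* We use repeatedly that a cover of a compact set by the interiors of finitely many convex bodies survives small perturbations of the bodies. Fix $J$ with $(1-\varepsilon^{2^{m+2}})^J<\varepsilon$.

**Step 1: covering by the whole facet.** Let $\Delta=\{\alpha\in\mathbb R^m_{>0}:z(\alpha)=1\}$. Let $\eta\in\Omega$ have distinct coordinates, and let $\sigma$ be $-1$ on the $t$ smallest. The remaining coordinates have sum $s_+>z(\eta)/2$.

Since $z(\eta)/2<1$, there is a $\beta\in\Delta$ with $\beta_i=\eta_iz(\eta)/(2s_+)$ wherever $\sigma_i=1$. Then $\eta-\sigma\beta\in\Delta$. So the sets $\Delta+\sigma\Delta$ cover almost all of $\Omega$.

**Step 2: pieces with disjoint $\xi$-ranges.** A *slice* is a centrally symmetric compact convex set $\Sigma\subset\Delta$ of dimension $m-2$, parallel to $L$. Every point of $\Delta$ is the centre of a slice. Since $m\ge3$, the form $z\circ\sigma$ is not a combination of $z$ and $\xi$. Hence $L_{\mathbb R}+\sigma\ker z=\mathbb R^m$, and the sets $\Sigma^\circ+\sigma\Delta$ are open.

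By Step 1, finitely many of these sets cover a compact subset of $\Omega$ of volume greater than $1-\varepsilon$. Make $J$ copies of this finite family of slices. Translate the slices slightly within $\Delta$, so that each copy still gives a cover and all slices have different $\xi$-values.

Let $\Delta_h\subset\Delta$ be the set where $\xi$ differs from all these values by more than $h$. By Fubini's theorem, as $h\downarrow0$ the open sets $\Sigma^\circ+\sigma\Delta_h$ increase to a subset of full measure of $\Sigma^\circ+\sigma\Delta$. So for small $h$ there is a compact $\mathcal K\subset\Omega$ of volume greater than $1-\varepsilon$ that is covered by the sets $\Sigma^\circ+\sigma\Delta_h$ of each copy.

The sets $\Gamma=\Sigma+[-h,h](e_2-e_1)$ are the pieces of type I. For small $h$ they lie in $\Delta$ and have disjoint $\xi$-ranges.

By compactness, for each copy there are finitely many slices $\Sigma'\subset\Delta_h$ such that the open sets $\Gamma^\circ+\sigma\Sigma'^\circ$ of that copy cover $\mathcal K$. Translate all these new slices slightly to make their $\xi$-values distinct, and then thicken them very slightly. These are the pieces of type II. Add two more thin pieces, numbered 1 and 2.

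We now have centrally symmetric pieces $\Gamma_a\subset\Delta$ with disjoint $\xi$-ranges and centres $o_a$. After small generic translations, they satisfy:

- **(P1)** For each copy, the sets $\Gamma_a^\circ+\sigma\Gamma_b^\circ$ cover $\mathcal K$, where $a$ and $b$ run over its pieces of types I and II respectively.
- **(P2)** The points $o_a$, $\sigma o_b$, $o_a+\sigma o_b$ formed from one copy differ from all such points formed from any other copy.

**Step 3: tilting.** Choose large $q_a$ by Lemma 3(ii), decreasing as the $\xi$-range of $\Gamma_a$ moves to the right. There is a convex function $\psi:[0,m-1]\to(0,m/\min q_a]$ with slope $1/q_a$ on a neighbourhood of $\xi(\Gamma_a)$ for each $a$.

Replace every point $\alpha$ of every piece by $\alpha-\psi(\xi(\alpha))e_1$. On the new pieces,
$$\lambda_a=q_a+\xi-q_a\psi(\xi).$$
This concave function of $\xi$ is constant on $\Gamma_a$ and strictly smaller on the other pieces. So the new pieces are real plates satisfying (A2). If the $q_a$ are large enough, (A1) holds strictly and (P1), (P2) persist.

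**Step 4: separating the echoes.** Fix $\eta\in\Gamma_a^\circ+\sigma\Gamma_b^\circ$. A decomposition $\eta=\alpha+\sigma\beta$ can be moved to $(\alpha+\delta,\beta-\sigma\delta)$ for any small $\delta\in\ker\lambda_a\cap\sigma\ker\lambda_b$. This changes $\alpha'+\tau\beta'$ by $\pm\delta\pm\tau\sigma\delta$. By Lemma 3(i), the change vanishes identically only for $\alpha+\sigma\beta$ and for the three echoes
$$|\alpha^*-\sigma\beta|=|\eta-2o_a|,\qquad|\alpha-\sigma\beta^*|=|\eta-2\sigma o_b|,\qquad|\alpha^*+\sigma\beta^*|=|\eta-2(o_a+\sigma o_b)|.$$

By (P2), for almost every $\eta$ these fixed echoes differ between different copies. All other echoes avoid any prescribed finite set when $\delta$ is generic. Choosing one decomposition from each copy in turn, we find that almost every $\eta\in\mathcal K$ has $J$ decompositions with pairwise disjoint sets of echoes.

**Step 5: choosing $\mathcal Z$.** All echoes lie in $\overline\Omega$. Take a randomly shifted cubical grid. Put each open cell meeting $\overline\Omega$ into $\mathcal Z$ independently with probability $\varepsilon$. Call $\eta$ *good* if it has a decomposition, with $a$ of type I and $b$ of type II, whose echoes all lie in $\mathcal Z$.

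Let the mesh tend to zero. Then $\mathbb E\operatorname{vol}\mathcal Z\to\varepsilon$. By Step 4 and the choice of $J$, almost every $\eta\in\mathcal K$ eventually fails to be good with probability less than $\varepsilon$. By Fatou's lemma, some outcome has
$$\operatorname{vol}\mathcal Z+\operatorname{vol}\{\eta\in\mathcal K:\eta\text{ is not good}\}<3\varepsilon .$$

A good decomposition extends affinely to good decompositions of all nearby $\eta$. So we can choose finitely many small disjoint cubes of good points as required. ∎

**Passing to the lattice.** Choose $\gamma_a\in\mathbb Z^m$ at bounded distance from $d\,o_a$, and put $P_a=\gamma_a+(dC_a\cap L_a)$. These plates are admissible for large $d$. Moreover, there is a $\delta_0>0$ such that the following holds for large $d$.

> **(∗)** Every lattice point of $dQ_i$ equals $\alpha+\sigma\beta$ with $\alpha\in P_a$ and $\beta\in P_b$, where $(a,b,\sigma)$ is the triple of $Q_i$. The points can be chosen so that, for all $\phi\in L_a$ and $\phi'\in L_b$ of norm at most $\delta_0d$, we have $\alpha+\phi\in P_a$ and $\beta+\phi'\in P_b$, and all echoes of $(\alpha+\phi,\beta+\phi',\sigma)$ lie in $d\mathcal Z$.

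To see this, scale the real decomposition by $d$ and round it into $\gamma_a+L_a$ and $\gamma_b+L_b$. The error in the sum is a bounded integer vector. Since $L_a+\sigma L_b=\mathbb Z^m$, bounded corrections remove it. Compactness of the $Q_i$ gives the uniform margin $\delta_0$.

## 5. Digit patterns

We now construct sets whose designated pairs have perfect sumsets, while all other pairs have small sumsets. The labelling by complementary subsets is the extremal example in Bollobás's two-families theorem.

For odd $\ell$, let $\mathbb I(\ell)=\{c\in\mathbb Z:|c|<\ell/2\}$. Let $B$ be odd, $R\ge1$ and $s=B^{2R}$. A *label* is an $R$-element subset $I$ of $\{0,\dots,2R-1\}$. Put $\mathbb D(I)=\sum_{r\in I}B^r\,\mathbb I(B)$. Then $\mathbb D(I)+\mathbb D(I^c)=\mathbb I(s)$, and this sum is *direct*, meaning that each element has a unique representation.

Put $T=\ell=s$ if $m$ is odd. Put $T=s^m$ and $\ell=s^{m-1}$ if $m$ is even. Fix a basis $h_1,\dots,h_t$ of $H$ and let
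$$F=\sum_i\mathbb I(\ell)h_i .$$
This is the set of lattice points of a symmetric box in $H_{\mathbb R}$.

For each triple $(a,b,\sigma)$ of Proposition 4, we define a rank-$m$ lattice $\Lambda$ and *patterns* $X_I\subset L_a$ and $Y_I\subset L_b$.

**Odd $m$.** The form $\lambda_a$ vanishes on $H$ but not on $\sigma H$, and the reverse holds for $\lambda_b\circ\sigma$. So these two forms are independent on the hyperplane spanned by $H\oplus\sigma H$. Hence some $w\in L_a\cap\sigma L_b$ lies outside that hyperplane. Put
$$\Lambda=H\oplus\sigma H\oplus\mathbb Zw,\qquad X_I=F+\mathbb D(I)w,\qquad Y_I=F+\mathbb D(I)\sigma w .$$

**Even $m$.** Now $t\ge2$, so $H$ has bases $(f_i)$ and $(g_i)$ with $\sigma f_1\in L_b$ and $\sigma g_1\in L_a$. Put $\Lambda=H\oplus\sigma H$ and
$$X_I=F+\ell\Big(\mathbb D(I)f_1+\mathbb D(I)\sigma g_1+\sum_{i\ge2}\mathbb I(s)f_i\Big),$$
$$Y_I=F+\ell\Big(\mathbb D(I)g_1+\mathbb D(I)\sigma f_1+\sum_{i\ge2}\mathbb I(s)g_i\Big).$$

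The vectors $w,f_i,g_i$ are fixed once for each triple, independently of $B$ and $R$.

**Lemma 5.** The following hold, with implied constants independent of $B$ and $R$.

(i) The sum $X_I+\sigma Y_{I^c}$ is direct. It is a set $\Theta\ni0$ of representatives for $\Lambda/T\Lambda$, and $\Theta$ does not depend on $I$.

(ii) Each pattern has $T^{m/2}$ elements, all of norm $O(T)$. It is a disjoint union of $\sqrt T$ translates of $F$.

(iii) If $Z,Z'$ are patterns with intersecting labels, possibly for different triples, then $\#(Z+\tau Z')=O(T^m/B)$ for every $\tau\in G$.

*Proof.* In the odd case, the sum in (i) is $F+\sigma F+\mathbb I(s)w$. In the even case it is
$$F+\sigma F+\ell\sum_i\big(\mathbb I(s)f_i+\mathbb I(s)\sigma g_i\big).$$
Since $F$ represents $H/\ell H$, this gives (i) and (ii).

For (iii), let $r$ lie in both labels. Separate out the $r$th digits. Each pattern is then the sum of a set of $T^{m/2}/B^{t+1}$ elements and $t+1$ progressions $cB^r\,\mathbb I(B)v$. Here $c=1$ for odd $m$, $c=\ell$ for even $m$, and $v$ ranges over a fixed finite set of integer vectors.

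The sum of the $2t+2$ progressions occurring in $Z+\tau Z'$ has $O(B^m)$ elements, because it lies in $cB^r$ times a lattice box of side $O(B)$. Thus $\#(Z+\tau Z')=O(T^mB^{m-2t-2})$, and $2t+2\ge m+1$. ∎

## 6. Proof of part (a)

Fix $\varepsilon$ and the data of Proposition 4. Next fix a small $\omega>0$, and then an $R$ with $\binom{2R}R\ge4\omega^{-m}$. Let $d\to\infty$, and let $B$ be the largest odd integer for which $T\le\omega d$. Then $B\to\infty$ and $T\sim\omega d$. Note that $d\Omega$ contains $(1+o(1))N$ lattice points, and $N\sim(2d)^m/m!$.

**Tiles.** By Lemma 5(i), for each triple $\mathbb Z^m$ is partitioned into translates of its set $\Theta$. Each translate has $T^m$ points and diameter $O(\omega d)$. For each $i$, use the partition for the triple of $Q_i$ and keep the translates contained in $dQ_i$. Call these *tiles*, and let $E$ be their total number. If $\omega$ is small enough, then
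$$(1-5\varepsilon)N\le ET^m\le N .\tag{3}$$

In particular $E\le2\omega^{-m}$ for large $d$. So we can give each tile $e$ a label $I_e$ such that the $2E$ labels $I_e,I_e^c$ are all distinct.

Write the tile $e$ as $\eta_e+\Theta$, and decompose $\eta_e=\alpha_e+\sigma\beta_e$ by (∗). Define two *patches*, which we call *partners*:
$$\alpha_e+X_{I_e},\qquad\beta_e+Y_{I_e^c}.$$
For small $\omega$, (∗) and Lemma 5 show that they lie in $P_a$ and $P_b$. Every point of the tile equals $\alpha+\sigma\beta$ with $\alpha$ in the first patch and $\beta$ in the second, and all its echoes lie in $d\mathcal Z$.

**The face.** Let $M$ be the least integer with $\binom M2\ge E$. By (3), $E$ is large when $\omega$ is small, so we may assume $M^2/2\le(1+\varepsilon)E$.

Identify the tiles with distinct edges of the complete graph on $M$ vertices. For each tile, give one of its patches to each endpoint of its edge.

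In each patch, number the $\sqrt T$ translates of $F$. For a vertex $\mu$ and $1\le i\le\sqrt T$, let $A_{\mu,i}$ list the centre of the $i$th translate in every patch at $\mu$.

There are $K=M\sqrt T=o(d)$ lists, and $F$ has radius $O(\omega d)$. So for small $\omega$, plates 1 and 2 satisfy the hypothesis of Proposition 2. We obtain a facial $W$ of dimension $MT^{m/2}$. By (3),
$$\tfrac12(\dim W)^2\le(1+\varepsilon)N .$$

**The products.** Let $\mathcal D$ consist of:

- the lattice points of $d\mathcal Z$; and
- all points $|\alpha'+\tau\beta'|$ with $\tau\in G$, $\alpha'\in\{\alpha,\alpha^*\}$ and $\beta'\in\{\beta,\beta^*\}$, where $\alpha,\beta$ lie in two patches that are not partners.

Two labels are disjoint only if they are complementary. So patches that are not partners have intersecting labels. The number of patches is bounded as $d\to\infty$, and reflections only translate a pattern and change its sign. Lemma 5(iii) therefore gives
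$$\#\mathcal D\le(3\varepsilon+o(1))N+O(E^2T^m/B)\le4\varepsilon N$$
for large $d$.

Let $\eta=\alpha+\sigma\beta$ be a point of the tile with edge $\{\mu,\mu'\}$, with $\alpha$ in its patch at $\mu$ and $\beta$ in its patch at $\mu'$. Each generator of $W_0$ belongs to one vertex and uses exactly one point from each patch at that vertex. Let $w$ be the generator at $\mu$ that uses $\alpha$ from this patch. Let $w'$ be the corresponding generator for $\beta$ at $\mu'$.

Among the pairs formed by a patch at $\mu$ and a patch at $\mu'$, only the pair belonging to this tile are partners. Consequently
$$ww'\equiv[\eta]\pmod{\operatorname{span}\{[\zeta]:\zeta\in\mathcal D\cap\mathbb N^m\}}.$$
The classes of the $[\eta]$ with $\eta\in\mathbb N^m\setminus\mathcal D$ are independent in the quotient, and the tiles are disjoint. Hence
$$\dim W^2\ge\dim W_0^2\ge ET^m-\#\mathcal D\ge(1-9\varepsilon)N .$$
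This proves (1), and with it part (a). ∎

## 7. Proof of parts (b) and (c)

This section depends only on §2, and its notation is independent of §§3–6.

Divide the variables into groups of size $B$. We discard fewer than $B$ leftover variables, and in (c) we treat each of the two sets of variables separately.

- In (b), let $\mathcal I$ consist of all $d$-element sets of groups, and put $r=\frac12\binom{2d}d$.
- In (c), let $\mathcal I$ consist of all pairs with one group from each set of variables, and put $d=r=2$.

Let $\mathcal J$ consist of the unions of two disjoint members of $\mathcal I$. Each $J\in\mathcal J$ splits in exactly $r$ unordered ways into two members of $\mathcal I$. For a set $I$ of groups, let $V_I=\bigotimes_{i\in I}\mathbb R^B$ be the space of forms multilinear in those groups. For fixed $B$, as the numbers of variables grow,
$$\#\mathcal J\cdot B^{2d}\sim N,\qquad(\#\mathcal I\cdot B^d)^2\sim2rN.\tag{4}$$

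Put $\rho=r^{-1/2}<1$. For each $I\in\mathcal I$, independently choose $\lfloor(1-\rho)B^d\rfloor$ random points. Their coordinates are independent uniform signs $\pm B^{-1/2}$ in the groups of $I$, and zero elsewhere. Let $W_I\subseteq V_I$ consist of the forms vanishing at these points, so that $\dim W_I\ge\rho B^d$.

By (F2), $\bigoplus_I V_I$ is facial. Forms in $V_{I'}$ vanish at the points chosen for $I\ne I'$. So $W=\bigoplus_I W_I$ is facial by (F1).

**Lemma 6.** As $B\to\infty$, we have $\mathbb E\dim W_I=(\rho+o(1))B^d$. For $J\in\mathcal J$,
$$\mathbb E\dim\sum_{J=I\sqcup I'}W_I\otimes W_{I'}=(1-o(1))B^{2d}.$$

*Proof.* Evaluation at a point chosen for $I$ is the inner product with a unit tensor $v=\bigotimes_{i\in I}v_i$. Thus $W_I=\ker M_I$, where $M_I=\sum_v vv^{\mathsf T}$. For $I\subset J$, let $M_I$ act on $V_J$, trivially on the other tensor factors. Write $\operatorname{tr}$ for the expected normalized trace. The following computation is in the spirit of the tensor models in [CC].

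*Moments.* Expand $\operatorname{tr}(M_{I_1}\cdots M_{I_l})$. Group the terms by the partition $\pi$ of $\{1,\dots,l\}$ recording which factors use the same sampled point. Each block of $\pi$ carries one set $I$. The number of terms for $\pi$ is $(1+o(1))((1-\rho)B^d)^{|\pi|}$.

Let $\pi_i$ consist of the blocks whose set contains the group $i$. Each term is a product over $i\in J$ of expected normalized traces of words in independent projections $v_iv_i^{\mathsf T}$. The $i$th factor equals
$$B^{-|\pi_i|}\big(\mathbf 1[\pi_i\text{ is noncrossing}]+O(1/B)\big).$$
This is the standard count in the moment proof of the Marchenko–Pastur law. Only closed walks using every edge an even number of times contribute, and the leading ones are the double trees.

Since $\sum_i|\pi_i|=d|\pi|$, we obtain
$$\lim_{B\to\infty}\operatorname{tr}(M_{I_1}\cdots M_{I_l})=\sum_\pi(1-\rho)^{|\pi|}.\tag{5}$$
The sum is over partitions with $I_j$ constant on blocks, in which two blocks cross only if their sets are complementary in $J$.

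*Freeness.* Merging the blocks in each connected component of the crossing graph of $\pi$ gives a noncrossing partition, and the weight in (5) is multiplicative over components. By the moment–cumulant formula, the free cumulants are given by the same sum restricted to connected $\pi$. They vanish unless all $I_j$ belong to a single splitting of $J$. Vanishing of mixed cumulants is equivalent to freeness [NS, Lecture 11]. So the $r$ pairs $(M_I,M_{J\setminus I})$ are asymptotically free.

*Kernel projections.* By (5), the mean spectral measure $\mu_B$ of $M_I$ converges in moments to the free Poisson law of rate $1-\rho$. This law is $\rho\delta_0+\mu'$, where $\mu'$ has compact support in $(0,\infty)$. Since $\mu_B(\{0\})\ge\rho$, it follows that $\mu_B(\{0\})\to\rho$. This is the first assertion.

Let $\Pi_I$ be the orthogonal projection onto $W_I$. Given $\delta>0$, choose a polynomial $f$ with $f(0)=1$ and $|f|\le\delta$ on the support of $\mu'$. For every $j\ge1$,
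$$\operatorname{tr}\big((\Pi_I-f(M_I))^{2j}\big)\le\int f^{2j}\,d(\mu_B-\rho\delta_0)\le\delta^{2j}+o(1).$$
By Hölder's inequality, asymptotic freeness passes to the $r$ projections $\Pi_I\otimes\Pi_{J\setminus I}$. By independence, each has limiting trace $\rho^2=1/r$. The mean spectral measure of their sum therefore converges to the $r$-fold free convolution of $(1-\frac1r)\delta_0+\frac1r\delta_1$.

For probability measures on $[0,\infty)$, the description of atoms in [BV] gives
$$(\mu\boxplus\nu)(\{0\})=\max\{0,\ \mu(\{0\})+\nu(\{0\})-1\}.$$
So this convolution has no atom at $0$, and the sum of the projections has expected nullity $o(B^{2d})$. Its range is $\sum W_I\otimes W_{I'}$. ∎

Given $\varepsilon$, fix $B$ so large that both $o(1)$ terms in Lemma 6 are at most $\varepsilon$. These terms do not depend on the number of groups.

The products $W_IW_{I'}=W_I\otimes W_{I'}$ for disjoint $I,I'$ lie in $W^2$, and the spaces $V_J$ are linearly independent. Apply Markov's inequality to the total excess $\sum_I(\dim W_I-\rho B^d)$ and to the total codimension in the spaces $V_J$. Both are nonnegative, so some choice of points gives
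$$\dim W\le(\rho+3\varepsilon)\,\#\mathcal I\,B^d,\qquad\dim W^2\ge(1-3\varepsilon)\,\#\mathcal J\,B^{2d}.$$
By (4) and $\rho^2r=1$, this is (1). Parts (b) and (c) follow. ∎
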